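\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\1}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\diam}{\mathrm{diam}}

\begin{document}

\title{{\bf Markov type and the converse of Ball's extension theorem}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ball's extension theorem bounds the loss in extending Lipschitz maps from subsets of a metric space $X$ into a Banach space $Y$ in terms of the Markov type $p$ constant of $X$ and the metric Markov cotype $p$ constant of $Y$. We prove that, for every $X$ and $Y$, the optimal loss for the $\ell_p$ powers of $X$ and $Y$ is \emph{equal} to the product of these two constants. Thus $X$ has Markov type 2 if and only if its powers have uniformly bounded Lipschitz extension into Hilbert space, and a dual space $Y$ has metric Markov cotype 2 if and only if Lipschitz maps from subsets of Hilbert space into $\ell_2(Y)$ extend. The powers cannot be omitted: we exhibit expander graphs with uniformly bounded Lipschitz extension into Hilbert space. We also obtain a non-linear form of Kwapie\'n's theorem: a Banach space $X$ is isomorphic to a Hilbert space if and only if Lipschitz maps from subsets of $\ell_2(X)$ into $\ell_2(X)$ extend.
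\end{abstract}

\section{Introduction}

This paper concerns two invariants that K. Ball \cite{Ball92} attached to the Lipschitz extension problem. Throughout, $1<p<\infty$, metric spaces have at least two points, and Banach spaces are real and non-zero. A \emph{chain} is a stationary, reversible Markov chain $\{Z_k\}_{k\ge0}$ on a finite set $W$, whose stationary measure has full support. For a map $f$ from $W$ to a metric space, put
$$
D_f(k)=\E\, d(f(Z_k),f(Z_0))^p .
$$
If $f$ takes values in a Banach space, put $\|f\|_p=(\E\|f(Z_0)\|^p)^{1/p}$. For $t>0$, let $\tau_t$ be a geometric random variable on $\{0,1,2,\ldots\}$ with mean $t$.

\begin{definition}\label{def:main}
A metric space $X$ has \emph{Markov type $p$} if there is an $M$ such that for every chain, every $t>0$ and every $f:W\to X$,
$$
\E\, D_f(\tau_t)\le M^p\, t\, D_f(1).
$$
A Banach space $Y$ has \emph{metric Markov cotype $p$} if there is an $N$ such that for every chain, every $t>0$ and every $g:W\to Y$, some $h:W\to Y$ satisfies
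$$
2\|h-g\|_p^p+t\,D_h(1)\le N^p\, \E\, D_g(\tau_t).
$$
The infima of such $M$ and $N$ are denoted $\cM_p(X)$ and $\cN_p(Y)$.
\end{definition}

Geometric times go back to Ball, who wrote them as resolvents. Later papers usually use a deterministic time for type and a uniformly distributed time for cotype. This changes the constants by factors depending only on $p$; see \cite{Ball92,MN13}.

Let $e(X,Y)$ be the infimum of those $K$ such that every $1$-Lipschitz map from a subset of $X$ to $Y$ has a $K$-Lipschitz extension to $X$. Let $e_0(X,Y)$ be the supremum of $e(T,Y)$ over finite subsets $T\subseteq X$. Then $e_0\le e$, and weak$^*$ compactness gives $e_0=e$ when $Y$ is a dual space. Ball's theorem, in the general form due to Mendel and Naor, reads as follows.

\begin{theorem}[\cite{Ball92,MN13}]\label{thm:ball}
For every metric space $X$ and Banach space $Y$, we have $e_0(X,Y)\le C_p\,\cM_p(X)\,\cN_p(Y)$, where $C_p$ depends only on $p$.
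\end{theorem}

Ball's aim was a non-linear version of Maurey's extension theorem \cite{Maurey74}, as requested by Johnson and Lindenstrauss \cite{JL84}. Much work has since gone into verifying his hypotheses. Markov type 2 holds for $2$-uniformly smooth spaces and trees \cite{NPSS06}, and for spaces of non-negative curvature \cite{Ohta09}. Ding, Lee and Peres \cite{DLP13} proved it for all spaces that threshold-embed into Hilbert space, including planar graphs and doubling spaces. Metric Markov cotype 2 holds for $2$-uniformly convex spaces \cite{Ball92} and, by a recent result, for $\ell_1$ \cite{OAI26b}.

These are all sufficient conditions for extension. They leave open whether Markov chains are intrinsic to the problem, or only one way of attacking it. We show that they are intrinsic.

\medskip
\noindent
{\bf The converse.}
Let $X^n$ be the $n$-fold product of $X$ with the metric $(\sum_i d(x_i,y_i)^p)^{1/p}$. Both invariants are unchanged by passing to such powers, since their definitions can be applied one coordinate at a time. Theorem \ref{thm:ball} therefore bounds $e_0(X^n,Y^n)$ uniformly in $n$. Our main result determines the best uniform bound.

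\begin{theorem}\label{thm:main}
For every $p\in(1,\infty)$, every metric space $X$ and every Banach space $Y$,
$$
\sup_{n\ge1}\, e_0(X^n,Y^n)=\cM_p(X)\,\cN_p(Y).
$$
In particular, if $X$ is a Banach space and $Y$ is a dual Banach space, then
$$
e(\ell_p(X),\ell_p(Y))=\cM_p(X)\,\cN_p(Y).
$$
\end{theorem}

Both sides may be infinite. Taking one of the spaces to be the real line shows that each invariant is itself an extension constant.

\begin{cor}\label{cor:hilbert}
Let $p=2$. For every metric space $X$ and every dual Banach space $Y$,
$$
\cM_2(X)=\sup_{n\ge1} e(X^n,\ell_2)\qquad\text{and}\qquad \cN_2(Y)=e(\ell_2,\ell_2(Y)).
$$
If $X$ is a Banach space, then $\cM_2(X)=e(\ell_2(X),\ell_2)$, and
\begin{equation}\label{eq:factor}
e(\ell_2(X),\ell_2(Y))=e(\ell_2(X),\ell_2)\cdot e(\ell_2,\ell_2(Y)).
\end{equation}
\end{cor}

Identity \eqref{eq:factor} does not mention Markov chains. It says that, for $\ell_2$ sums, the extension problem splits into a problem about the source and a problem about the target, each tested against Hilbert space. Maurey's theorem has the same structure, because the operators in it factor through Hilbert space. Lipschitz maps admit no such factorization (see the discussion of Laakso graphs in \cite{DLP13}), but the extension constant factors nonetheless.

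The corollary also turns every failure of Ball's hypotheses into a non-extendable map. For example, non-reflexive spaces have no non-trivial Markov type \cite{OAI26a}, so $e(\ell_2(J),\ell_2)=\infty$ for James' non-reflexive space $J$ of type 2 \cite{James78}. Applied to the metric $d^{p/2}$, it shows that for $p\le2$ a Banach space $X$ has Markov type $p$ exactly when $(p/2)$-H\"older maps from subsets of $\ell_p(X)$ into $\ell_2$ extend.

Since no constant is lost, there are isometric consequences too. Ohta \cite{Ohta09} proved that spaces of non-negative curvature have Markov type 2 with constant $1+\sqrt2$. Ohta and Pichot \cite{OP09} showed that constant 1 forces non-negative curvature. With geometric times, constant 1 is a characterization.

\begin{cor}\label{cor:alex}
A complete geodesic space $X$ has non-negative Alexandrov curvature if and only if $\cM_2(X)=1$.
\end{cor}

\medskip
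\noindent
{\bf The need for powers.}
Powers of the target cannot be omitted from Theorem \ref{thm:main}: $e(X,\ell_\infty)=1$ for every $X$, whereas $\cN_2(\ell_\infty)=\infty$ by Lemma \ref{lem:gauss}. The corresponding fact for the source requires an extension theorem that does not come from Markov type.

\begin{theorem}\label{thm:expanders}
There is a sequence of $3$-regular expander graphs $\{\mathsf G_j\}$, with their shortest-path metrics, such that $\sup_j e(\mathsf G_j,\ell_2)<\infty$. Consequently, there is a metric space $X$ with $e(X,\ell_2)<\infty$ that has Markov type $p$ for no $p>1$.
\end{theorem}

We do not know whether the source in this theorem can be a Banach space.

\begin{question}
If $X$ is a Banach space and $e(X,\ell_2)<\infty$, must $X$ have Markov type 2?
\end{question}

\medskip
\noindent
{\bf Kwapie\'n's theorem.}
A Banach space of type 2 and cotype 2 is isomorphic to a Hilbert space \cite{Kwapien72}. Ding, Lee and Peres \cite{DLP13} sought non-linear versions of this in terms of embeddings. They asked in particular whether Markov type 2 and metric cotype 2 force a threshold embedding into Hilbert space, and Eskenazis, Mendel and Naor \cite{EMN25} showed that they do not. Theorem \ref{thm:main} gives a version in terms of extension, which is an isomorphic converse to Kirszbraun's theorem \cite{Kirsz34}. Let $d_X\in[1,\infty]$ be the Banach--Mazur distance from $X$ to a Hilbert space.

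\begin{theorem}\label{thm:kwapien}
Every Banach space $X$ satisfies $d_X\le e(\ell_2(X),\ell_2(X))\le d_X^2$.
\end{theorem}

\medskip
\noindent
{\bf Related work.}
The closest precedent is linear. Milman and Pisier \cite{MP86} showed that if Hilbert-valued operators extend from all subspaces of $X$, then $X$ has weak type 2. If this is assumed of $\ell_2(X)$, it follows that $X$ has type 2; see \cite{Pisier89}, and \cite{CN03} for further results. Those arguments use linear maps on subspaces, so they cannot detect the difference between type and Markov type.

Several of our ingredients are known. The duality argument in Section \ref{sec:upper} is Ball's. Attaching pendant points is a standard way of obstructing extension \cite{JLS86,Lang99,NR17}. Graphs of large girth were tied to Markov type in \cite{LMN02}. Lemma \ref{lem:model} is a case of the approximation of free group actions by finite ones \cite{Bowen03}, and Lemma \ref{lem:cover} uses the $\mathbb Z_2$-homology covers of \cite{AGS12}. The sparsity of small sets in random graphs was used for embedding purposes in \cite{ABLT06,MN15}.

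\subsection{Outline of our approach}

By duality, extension problems are questions about electrical networks with boundary. In Section \ref{sec:networks} we define network versions of Markov type and cotype, and prove that they equal the constants of Definition \ref{def:main}. The tool is a chain on the $n$-th power of a network that moves one coordinate until it reaches the boundary, and then picks a new one. This gives the upper bound in Theorem \ref{thm:main}.

The lower bound faces a basic difficulty. Ball's invariants describe the \emph{average} behavior of a chain, while a counterexample to extension must be Lipschitz on \emph{all} pairs of boundary points. Powers are used to bridge this gap. We index many copies of a chain by a graph of large girth, so that the distance between any two nearby vertices is exactly an expected displacement of the chain. We do this for a fast chain in the source and a slow chain in the target. The chains of Section \ref{sec:networks} have $D_f(k)$ almost linear in $k$, so the two can be matched without loss. Any Lipschitz extension of the resulting map is then averaged to produce the function $h$ of Definition \ref{def:main}. This is carried out in Section \ref{sec:main}.

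Sections \ref{sec:expanders} and \ref{sec:kwapien} prove Theorems \ref{thm:expanders} and \ref{thm:kwapien}.

\section{Networks and their powers}
\label{sec:networks}

A \emph{network} is a triple $(V,c,B)$. Here $V$ is a finite set and $c$ is a symmetric probability measure on $V\times V$ with $c(v):=\sum_u c(v,u)>0$ for all $v$. The \emph{boundary} $B\subseteq V$ meets every connected component of the support of $c$. Let $\{Z_k\}$ be the chain on $V$ for which $(Z_0,Z_1)$ has law $c$, and let $\sigma=\min\{k\ge1: Z_k\in B\}$. For $f:V\to X$, define
$$
\cE(f)=\E\, d(f(Z_0),f(Z_1))^p,\qquad
\cE^*(f)=\E\left[\1_{\{Z_0\in B\}}\, d(f(Z_0),f(Z_\sigma))^p\right].
$$
The second quantity depends only on $f|_B$. For $g:B\to Y$, define
$$
\cE_{\min}(g)=\inf\{\cE(h): h:V\to Y,\ h|_B=g\}.
$$
Let $\cM^*_p(X)$ and $\cN^*_p(Y)$ be the least constants in $[0,\infty]$ such that, for all networks and all such maps,
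$$
\cE^*(f)\le \cM_p^*(X)^p\,\cE(f)\qquad\text{and}\qquad \cE_{\min}(g)\le \cN_p^*(Y)^p\,\cE^*(g).
$$
If $\cE(f)=0$ then $\cE^*(f)=0$, and if $\cE^*(g)=0$ then $\cE_{\min}(g)=0$, because the map is then constant on each component. Taking $B=V$ shows that both constants are at least 1.

Call a chain or a network \emph{rational} if the law of $(Z_0,Z_1)$ has rational weights. All three energies are continuous in $c$ when its support is fixed. So rational networks suffice to compute $\cM^*_p$ and $\cN_p^*$.

\medskip

Fix a network and an integer $n\ge1$. Let $\nu$ be the probability measure on $B$ proportional to $c(\cdot)$. Let $W_n$ be the set of points of $V^n$ with at most one coordinate outside $B$. We define a chain $\{\hat Z_k\}$ on $W_n$ by giving the law of $(\hat Z_0,\hat Z_1)$. Choose $I\in\{1,\ldots,n\}$ uniformly. Let the pair of $I$-th coordinates have law $c$. Let the other coordinates be independent with law $\nu$, and the same at both times.

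This law is symmetric, and it is rational if $c$ is. Given $\hat Z_0=z\in B^n$, the index $I$ is uniform, because $c(z_i)\prod_{j\ne i}\nu(z_j)$ does not depend on $i$. The chain therefore evolves as follows. At each visit to $B^n$ it picks a uniformly random coordinate, independently of the past. It then moves that coordinate according to $\{Z_k\}$ until it is back in $B$.

For $f:V\to X$, let $f_n:W_n\to X^n$ be the map that applies $f$ in each coordinate.

\begin{lemma}\label{lem:linear}
Let $\Delta=\diam(f(V))^p$. Then $D_{f_n}(1)=\cE(f)$, and for every $k\ge0$,
$$
D_{f_n}(k)\le n\Delta\qquad\text{and}\qquad
\left|D_{f_n}(k)-k\,\cE^*(f)\right|\le \Delta\left(3+\frac{k^2}{n}\right).
$$
\end{lemma}

\begin{proof}
Only the last inequality needs proof. The visits to $B^n$ divide the first $k$ steps into blocks, and a single coordinate is used in each block. Call a block \emph{complete} if it begins and ends in $B^n$. At most two blocks are incomplete. The \emph{cost} of a complete block is the $p$-th power of the distance between the values of $f_n$ at its two ends. Let $Q$ be the total cost of the complete blocks. Summing over the possible starting times and using stationarity gives
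$$
\E\, Q=\sum_{l=1}^k \E\left[\1_{\{Z_0\in B,\ \sigma\le l\}}\, d(f(Z_0),f(Z_\sigma))^p\right].
$$
By Kac's formula, $\E[\1_{\{Z_0\in B\}}\sigma]=1$. Hence
$$
0\le k\,\cE^*(f)-\E\, Q\le \Delta\sum_{l\ge1}\pr(Z_0\in B,\ \sigma>l)\le\Delta .
$$

Call a block \emph{regular} if it is complete and no other block uses its coordinate. Let $J$ be the number of blocks that are not regular. Each of $Q$ and $d(f_n(\hat Z_0),f_n(\hat Z_k))^p$ equals the total cost of the regular blocks plus a term in $[0,\Delta J]$. So they differ by at most $\Delta J$.

A block that starts at time $j$ repeats an earlier coordinate with probability at most $j/n$. The expected number of repeats is thus at most $k^2/(2n)$. At most twice as many blocks share a coordinate, so $\E J\le 2+k^2/n$.
\end{proof}

The next lemma says that a smooth approximation on $W_n$ yields a good extension on the original network. Given $g:B\to Y$, we extend it to $V$ in some fixed way, so that $g_n$ is defined.

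\begin{lemma}\label{lem:smooth}
For every $H:W_n\to Y^n$,
$$
\cE_{\min}(g)^{1/p}\le D_H(1)^{1/p}+2n^{-1/p}\|H-g_n\|_p .
$$
\end{lemma}

\begin{proof}
For $v\in V$, let $h(v)$ be the expectation of $H_I(z)$, where $I$ is uniform, $z_I=v$, and the other coordinates of $z$ are independent with law $\nu$. By Jensen's inequality,
$$
\cE(h)\le\E\|H_I(\hat Z_1)-H_I(\hat Z_0)\|^p\le D_H(1).
$$
Since $I$ is uniform given any value of $\hat Z_0$ in $B^n$, we also have
$$
\sum_{b\in B}c(b)\|h(b)-g(b)\|^p\le
\E\left[\1_{\{\hat Z_0\in B^n\}}\|(H-g_n)_I(\hat Z_0)\|^p\right]\le\frac1n\|H-g_n\|_p^p .
$$
Now replace $h$ by $g$ on $B$. By Minkowski's inequality, this increases $\cE(h)^{1/p}$ by at most $2n^{-1/p}\|H-g_n\|_p$.
\end{proof}

\begin{prop}\label{prop:equal}
$\cM_p^*(X)=\cM_p(X)$ and $\cN_p^*(Y)=\cN_p(Y)$.
\end{prop}

\begin{proof}
Take a chain on $W$ with stationary measure $\pi$ and transition matrix $P$, and fix $t>0$. Form a network on $W\times\{0,1\}$ with boundary $W\times\{1\}$ and non-zero weights
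$$
c((x,0),(y,0))=\frac{t\,\pi(x)P(x,y)}{t+2},\qquad c((x,0),(x,1))=c((x,1),(x,0))=\frac{\pi(x)}{t+2}.
$$
Between consecutive visits to the boundary, the walk makes $\tau_t$ steps of the original chain. Consider the map that equals $h$ on $W\times\{0\}$ and $g$ on $W\times\{1\}$. It satisfies
$$
(t+2)\,\cE=2\,\E\, d(h(Z_0),g(Z_0))^p+t\,D_h(1),\qquad (t+2)\,\cE^*=\E\, D_g(\tau_t).
$$
Taking $h=g$ gives $\cM_p\le\cM_p^*$. Minimizing over $h$ gives $\cN_p\le\cN_p^*$.

Conversely, fix a network and $f:V\to X$. Apply Definition \ref{def:main} to each coordinate of $f_n$ and use Lemma \ref{lem:linear}:
$$
t\,\cE^*(f)-\Delta\left(3+\frac{\E\tau_t^2}{n}\right)\le \E\, D_{f_n}(\tau_t)\le\cM_p(X)^p\,t\,\cE(f).
$$
Letting $n\to\infty$ and then $t\to\infty$ gives $\cM_p^*\le\cM_p$.

Now fix $g:B\to Y$ and $N>\cN_p(Y)$. Working in each coordinate, we find $H:W_n\to Y^n$ with
$$
2\|H-g_n\|_p^p+t\,D_H(1)\le N^p\left(t\,\cE^*(g)+\Delta\left(3+\frac{\E\tau_t^2}{n}\right)\right),
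$$
where $\Delta=\diam(g(V))^p$. For fixed $t$, the quantity $\|H-g_n\|_p$ stays bounded as $n\to\infty$. Lemma \ref{lem:smooth} therefore gives $\cE_{\min}(g)\le N^p(\cE^*(g)+3\Delta/t)$. Let $t\to\infty$.
\end{proof}

In the target we shall need an upper bound on the displacement at all times, including $k\approx n$, where the error in Lemma \ref{lem:linear} matters. We obtain it by mixing many values of $n$.

\begin{lemma}\label{lem:target}
Fix a rational network and $g:B\to Y$. There is a constant $C_g$ such that for every $\e>0$ there are a rational chain on a set $W'$, an integer $n'$ and a map $G:W'\to Y^{n'}$ with the following properties.
\begin{enumerate}
\item[(i)] $D_G(k)\le(\cE^*(g)+\e)k+C_g$ for all $k\ge1$.
\item[(ii)] $\cE_{\min}(g)^{1/p}\le D_H(1)^{1/p}+\e\|H-G\|_p$ for all $H:W'\to Y^{n'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta=\diam(g(V))^p$ and $C_g=3\Delta$. Choose integers $J\ge1$ and $n_0$ with $4\Delta/J\le\e$ and $2n_0^{-1/p}\le\e$. Put $n_j=2^jn_0$ and $n'=n_J$. Let $W'$ be the disjoint union of $W_{n_1},\ldots,W_{n_J}$. The chain picks one of these sets uniformly and stays in it. On $W_{n_j}$, let $G$ be $g_{n_j}$ padded with zeros.

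By Lemma \ref{lem:linear},
$$
D_{g_{n_j}}(k)\le k\,\cE^*(g)+3\Delta+\Delta k\min\left\{\frac{k}{n_j},\frac{n_j}{k}\right\}.
$$
The minima sum to at most $4$ over $j$, so averaging gives (i). For (ii), apply Lemma \ref{lem:smooth} on $W_{n_j}$ to the first $n_j$ coordinates of $H$. Then average over $j$, using the concavity of $x\mapsto x^{1/p}$.
\end{proof}

\section{Markov type, cotype and extension constants}
\label{sec:main}

We first prove the upper bound in Theorem \ref{thm:main}. Section \ref{sec:models} contains two constructions with free groups, which are used for the lower bound in Section \ref{sec:lower}.

\subsection{The upper bound}
\label{sec:upper}

\begin{prop}\label{prop:upper}
$e_0(X,Y)\le\cM_p(X)\,\cN_p(Y)$.
\end{prop}

\begin{proof}
Let $S\subseteq T\subseteq X$ be finite and non-empty, and let $g:S\to Y$ be $1$-Lipschitz. Suppose that $K>\cM_p(X)\cN_p(Y)$ and that $g$ has no $K$-Lipschitz extension to $T$.

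Consider the vectors $(x_{uv})$, indexed by the two-element subsets of $T$, such that $x_{uv}\ge\|h(u)-h(v)\|^p$ for some extension $h$ of $g$ and all $u\neq v$. They form a convex, upward closed set that does not contain $(K^pd(u,v)^p)$. By separation, there are symmetric weights $c(u,v)\ge0$, not all zero, such that
\begin{equation}\label{eq:sep}
\inf_h\sum_{u\ne v}c(u,v)\|h(u)-h(v)\|^p\ge K^p\sum_{u\ne v}c(u,v)\,d(u,v)^p>0 .
\end{equation}

Components of the support of $c$ that miss $S$ contribute nothing to the infimum, since $h$ may be constant on them. Deleting them and the isolated points preserves \eqref{eq:sep}. After normalization, what remains is a network $(V,c,V\cap S)$. Let $\iota:V\to X$ be the inclusion. By Proposition \ref{prop:equal} and the Lipschitz condition,
$$
\cE_{\min}(g)\le\cN_p(Y)^p\,\cE^*(g)\le\cN_p(Y)^p\,\cE^*(\iota)\le\cN_p(Y)^p\,\cM_p(X)^p\,\cE(\iota).
$$
This contradicts \eqref{eq:sep}.
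\end{proof}

\subsection{Finite models of tree-indexed chains}
\label{sec:models}

Let $\F$ be the free group on $r$ generators, and let $\Sigma$ be the set of the generators and their inverses. Write $|w|$ for reduced word length. All actions of $\F$ are on the right.

A chain on $W$ defines a random function $\xi:\F\to W$, the \emph{tree-indexed chain}. The value $\xi(1)$ is stationary. Whenever $s\in\Sigma$ and $|ws|>|w|$, the value $\xi(ws)$ is obtained from $\xi(w)$ by an independent step of the chain. By reversibility, $w\mapsto\xi(sw)$ has the same law as $\xi$ for every $s\in\Sigma$. Moreover, $(\xi(1),\xi(w))$ has the law of $(Z_0,Z_{|w|})$.

\begin{lemma}\label{lem:model}
For every rational chain and every $L\ge1$, there are a finite set $\Omega$ with an action of $\F$ and a map $\zeta:\Omega\to W$ with the following property. For a uniformly random $\omega\in\Omega$, the family $(\zeta(\omega w))_{|w|\le L}$ has the same law as $(\xi(w))_{|w|\le L}$.
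\end{lemma}

\begin{proof}
Let $\mathbb B=\{w:|w|\le L\}$. By rationality, there is a finite multiset $\Omega$ of functions $\mathbb B\to W$ whose uniform measure is the law of $\xi|_{\mathbb B}$. Fix a generator $s$. On $\{w\in\mathbb B: sw\in\mathbb B\}$, the random functions $w\mapsto\omega(sw)$ and $w\mapsto\omega(w)$ have the same law. So there is a permutation $\omega\mapsto\omega s$ of $\Omega$ such that
$$
(\omega s)(w)=\omega(sw)\qquad\text{whenever } w,sw\in\mathbb B .
$$
The inverse permutation satisfies the same identity with $s^{-1}$ in place of $s$. These permutations define an action of $\F$.

Put $\zeta(\omega)=\omega(1)$. We claim that $\zeta(\omega w)=\omega(w)$ for all $\omega\in\Omega$ and $w\in\mathbb B$. Indeed, if $w=sw'$ is reduced, then induction on the length gives $\zeta(\omega w)=\zeta((\omega s)w')=(\omega s)(w')=\omega(w)$.
\end{proof}

The second construction gives a Hamming metric in which all nearby points are joined by short words.

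\begin{lemma}\label{lem:cover}
Let $L\ge2$, and let $\Omega,\Omega'$ be finite sets with actions of $\F$. There are a finite quotient $\Gamma$ of $\F$ through which both actions factor, a subset $U$ of a finite Hamming cube with Hamming distance $\rho$, an action of $\F$ on $U$, and a map $\gamma:U\to\Gamma$, such that:
\begin{enumerate}
\item[(i)] $\gamma(us)=\gamma(u)s$ and $\rho(u,us)=1$ for all $u\in U$ and $s\in\Sigma$;
\item[(ii)] if $\rho(u,v)=k\le L$, then $v=uw$ for some $w\in\F$ with $|w|=k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\F$ is residually finite, we can choose $\Gamma$ so that both actions factor through it and its Cayley graph is a simple $2r$-regular graph of girth greater than $L$. Let $U$ consist of the sets $u$ of edges of this graph whose boundary modulo 2 has the form $\delta_1+\delta_{\gamma}$. The element $\gamma=\gamma(u)$ is determined by $u$. Let $us$ be the symmetric difference of $u$ with the single edge $\{\gamma(u),\gamma(u)s\}$. This defines an action satisfying (i).

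Suppose that the symmetric difference of $u$ and $v$ has $k$ edges, where $1\le k\le L$. It contains no cycle, and its boundary is $\delta_{\gamma(u)}+\delta_{\gamma(v)}$. A non-empty forest with at most two vertices of odd degree is a path, so it is a path from $\gamma(u)$ to $\gamma(v)$. The labels along this path form the required reduced word.
\end{proof}

\subsection{The lower bound}
\label{sec:lower}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The inequality $\sup_n e_0(X^n,Y^n)\le\cM_p(X)\cN_p(Y)$ follows by applying Proposition \ref{prop:upper} to the powers. For the reverse inequality, let $K>\sup_n e_0(X^n,Y^n)$ be finite. Fix a rational network with a map $f:V\to X$, and a second rational network with a $Y$-valued map $g$ on its boundary. Put
$$
a=\cE^*(f),\qquad b=\cE(f),\qquad a'=\cE^*(g),\qquad b'=\cE_{\min}(g),
$$
and assume that $a,a'>0$. By Proposition \ref{prop:equal}, it suffices to prove that
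\begin{equation}\label{eq:goal}
K^p\ge\frac ab\cdot\frac{b'}{a'} .
\end{equation}

\medskip
\noindent
{\bf Choice of parameters.}
Let $\kappa=a/a'$ and $\Delta=\diam(f(V))^p$. With $C_g$ as in Lemma \ref{lem:target}, define $R>0$ by
$$
2R^p=4\Delta+\kappa\, C_g .
$$
Now fix $\e>0$, noting that $R$ does not depend on $\e$. Let $G:W'\to Y^{n'}$ and the chain $\{Z'_k\}$ on $W'$ be given by Lemma \ref{lem:target}. Write $P$ for its transition matrix. Choose an integer $L\ge2$ with
\begin{equation}\label{eq:L}
\e L\ge\kappa\,\diam(G(W'))^p .
\end{equation}
Let $n=L^2$, and let $F=f_n:W_n\to X^n$ be formed from the first network. By Lemma \ref{lem:linear},
\begin{equation}\label{eq:fast}
D_F(1)=b\qquad\text{and}\qquad D_F(k)\ge ak-4\Delta\quad\text{for }k\le L .
\end{equation}
Finally, let $p'=p/(p-1)$. By the law of large numbers, we can choose $r$ so that
\begin{equation}\label{eq:binomial}
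\left(\E\left|\frac{\mathrm{Bin}(2r,P(x,y))}{2r\,P(x,y)}-1\right|^{p'}\right)^{1/p'}\le\e
\qquad\text{whenever }P(x,y)>0 .
\end{equation}
With these values of $r$ and $L$, apply Lemma \ref{lem:model} to the chains on $W_n$ and $W'$, obtaining $(\Omega,\zeta)$ and $(\Omega',\zeta')$. Then apply Lemma \ref{lem:cover} to obtain $U$, $\rho$ and $\gamma$.

\medskip
\noindent
{\bf The map to be extended.}
Give $\Omega$ and $\Omega'$ their uniform probability measures. For $u\in U$, define $\Phi(u)\in L_p(\Omega;X^n)$ and $\Psi(u)\in L_p(\Omega';Y^{n'})$ by
$$
\Phi(u)(\omega)=F(\zeta(\omega\gamma(u))),\qquad \Psi(u)(\omega)=G(\zeta'(\omega\gamma(u))).
$$
Suppose that $\rho(u,v)=k\le L$. Then $v=uw$ with $|w|=k$. Since $\omega\gamma(u)$ is uniform, Lemma \ref{lem:model} gives
\begin{equation}\label{eq:exact}
d(\Phi(u),\Phi(v))^p=D_F(k),\qquad \|\Psi(u)-\Psi(v)\|^p=D_G(k).
\end{equation}

Let $\{\mathbf e_u\}$ be the standard basis of $\R^U$. Define a metric on $T=U\times\{0,1\}$ by
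$$
d_T((u,i),(v,j))^p=d(\Phi(u),\Phi(v))^p+\e\rho(u,v)+R^p\,\|i\mathbf e_u-j\mathbf e_v\|_1 .
$$
The last two terms are multiples of Hamming distances, which can be realized using two points of $X$. So $T$ is a subset of a finite $\ell_p$ product of copies of $X$ with positive weights. Approximating the weights by rationals and repeating coordinates, we can embed $T$ into powers of $X$ with distortion arbitrarily close to 1. Also, $L_p(\Omega';Y^{n'})$ is linearly isometric to a power of $Y$, and each power of $Y$ is $1$-complemented in the higher ones. Hence
\begin{equation}\label{eq:canextend}
e\big(T,L_p(\Omega';Y^{n'})\big)<K .
\end{equation}

Define $\psi$ on $U\times\{1\}$ by $\psi(u,1)=\Psi(u)$. We claim that $\psi$ is $\lambda$-Lipschitz, where
$$
\lambda^p=\frac{1+\e/a'}{\kappa}.
$$
Let $k=\rho(u,v)\ge1$. If $k\le L$, then \eqref{eq:fast} and \eqref{eq:exact} give
$$
d_T((u,1),(v,1))^p\ge ak-4\Delta+2R^p=\kappa(a'k+C_g),
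$$
while Lemma \ref{lem:target}(i) gives $\|\Psi(u)-\Psi(v)\|^p\le(1+\e/a')(a'k+C_g)$. If $k>L$, then \eqref{eq:L} gives
$$
d_T((u,1),(v,1))^p\ge\e L\ge\kappa\,\|\Psi(u)-\Psi(v)\|^p .
$$
This proves the claim.

By \eqref{eq:canextend}, $\psi$ has a $K\lambda$-Lipschitz extension to $T$. Let $\varphi(u)$ be its value at $(u,0)$. For all $u\in U$ and $s\in\Sigma$,
\begin{equation}\label{eq:phi}
\|\varphi(us)-\varphi(u)\|\le K\lambda(b+\e)^{1/p},\qquad \|\varphi(u)-\Psi(u)\|\le K\lambda R .
\end{equation}

\medskip
\noindent
{\bf Averaging the extension.}
For $\theta=(u,\omega)\in U\times\Omega'$ and $s\in\Sigma$, write
$$
\theta s=(us,\omega),\qquad z(\theta)=\zeta'(\omega\gamma(u))\in W',\qquad \varphi(\theta)=\varphi(u)(\omega)\in Y^{n'} .
$$
Let $\theta$ and $s$ be independent and uniform. Then $(\theta,s)$ and $(\theta s,s^{-1})$ have the same law. By Lemma \ref{lem:model}, the pair $(z(\theta),z(\theta s))$ has the law of $(Z'_0,Z'_1)$.

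For $x,y\in W'$ with $P(x,y)>0$, define
$$
H(x)=\E[\varphi(\theta)\mid z(\theta)=x],\qquad
H(x,y)=\E[\varphi(\theta)\mid z(\theta)=x,\ z(\theta s)=y].
$$
Let $\eta(x)^p=\E[\|\varphi(\theta)-G(x)\|^p\mid z(\theta)=x]$. By Jensen's inequality and \eqref{eq:phi},
\begin{equation}\label{eq:close}
\|H-G\|_p\le\|\eta\|_p\le K\lambda R .
\end{equation}
The symmetry of $(\theta,s)$ gives $H(y,x)=\E[\varphi(\theta s)\mid z(\theta)=x,\ z(\theta s)=y]$. So Jensen's inequality and \eqref{eq:phi} also give
\begin{equation}\label{eq:edges}
\left(\E\|H(Z'_0,Z'_1)-H(Z'_1,Z'_0)\|^p\right)^{1/p}\le K\lambda(b+\e)^{1/p}.
\end{equation}

It remains to compare $H(x,y)$ with $H(x)$. Let $q_y(\theta)$ be the fraction of those $s'\in\Sigma$ with $z(\theta s')=y$. Given $z(\theta)=x$, the variable $2r\,q_y(\theta)$ has law $\mathrm{Bin}(2r,P(x,y))$, by Lemma \ref{lem:model}. In particular, $q_y(\theta)/P(x,y)$ has conditional mean 1. Hence
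$$
H(x,y)-H(x)=\E\left[\big(\varphi(\theta)-G(x)\big)\left(\frac{q_y(\theta)}{P(x,y)}-1\right)\ \Big|\ z(\theta)=x\right].
$$
By H\"older's inequality and \eqref{eq:binomial}, this vector has norm at most $\e\,\eta(x)$. Together with \eqref{eq:close} and \eqref{eq:edges}, this yields
$$
D_H(1)^{1/p}\le K\lambda\left((b+\e)^{1/p}+2\e R\right).
$$
Lemma \ref{lem:target}(ii) and \eqref{eq:close} now imply
$$
(b')^{1/p}\le K\lambda\left((b+\e)^{1/p}+3\e R\right).
$$
As $\e\to0$ we have $\lambda^p\to a'/a$, and \eqref{eq:goal} follows.

Finally, suppose that $X$ is a Banach space and $Y$ is a dual space. Then $\ell_p(Y)$ is a dual space, and working in each coordinate gives $\cM_p(\ell_p(X))=\cM_p(X)$ and $\cN_p(\ell_p(Y))=\cN_p(Y)$. So Proposition \ref{prop:upper} bounds $e(\ell_p(X),\ell_p(Y))$ from above. The matching lower bound holds because $X^n\subseteq\ell_p(X)$ and $Y^n$ is $1$-complemented in $\ell_p(Y)$.
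\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hilbert}]
Kirszbraun's theorem and Theorem \ref{thm:main} give $\cM_2(\R)\cN_2(\R)=1$. Both factors are at least 1, so both equal 1, and the same holds for $\ell_2$. Theorem \ref{thm:main} with $Y=\ell_2$ gives the formulas for $\cM_2(X)$. With $X=\R$ it gives the formula for $\cN_2(Y)$. Substituting these back into the theorem gives \eqref{eq:factor}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:alex}]
If $X$ has non-negative curvature, so does $X^n$. Lang and Schroeder \cite{LS97} proved that Hilbert-valued Lipschitz maps on subsets of such a space extend without loss. Hence $\cM_2(X)=1$ by Corollary \ref{cor:hilbert}.

Conversely, suppose that $\cM_2(X)=1$. Apply Proposition \ref{prop:equal} to a star whose leaves form the boundary. For all $x_0,x_1,\ldots,x_m\in X$ and all probability vectors $(\mu_i)_{i=1}^m$, we get
$$
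\sum_{i,j}\mu_i\mu_j\,d(x_i,x_j)^2\le2\sum_i\mu_i\,d(x_i,x_0)^2 .
$$
By a theorem of Sturm \cite{Sturm99}, a complete geodesic space satisfying these inequalities has non-negative curvature.
\end{proof}

\section{Lipschitz extension on random regular graphs}
\label{sec:expanders}

We now prove Theorem \ref{thm:expanders}. On an expander, a Hilbert-valued Lipschitz map is close to a constant outside a small set. In a random regular graph, small sets are nearly forests, and there the map can be smoothed by averaging along paths.

\begin{lemma}\label{lem:sparse}
There are $3$-regular graphs, with an arbitrarily large number $n$ of vertices and with spectral gap bounded away from zero, that have the following property. For every $r\ge1$, each set $Q$ of at most $e^{-r}n$ vertices spans at most $(1+10/r)|Q|$ edges.
\end{lemma}

\begin{proof}
Consider the configuration model. Let $1\le s<n$ and $m=\lceil(1+10/\log(n/s))s\rceil$. A set of $s$ vertices can span $m$ edges only if $m\le 3s/2$, which forces $s\le e^{-20}n$. In that case, the expected number of sets of size $s$ that span at least $m$ edges is at most
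$$
\binom ns\binom{\binom{3s}{2}}{m}(2n)^{-m}\le\left(\frac{en}{s}\right)^s\left(\frac{7s}{n}\right)^m\le\left(e\cdot7^{3/2}\cdot e^{-10}\right)^s\le400^{-s}.
$$
These bounds sum to less than $1/100$. On the other hand, with probability tending to $e^{-2}$ the graph is simple and has spectral gap at least a positive absolute constant \cite{Bol88,Bol01}.
\end{proof}

Fix such a graph $\mathsf G=(V,E)$. All implied constants below are absolute. We use two standard consequences of the spectral gap (see, e.g., \cite{HLW06}).
\begin{enumerate}
\item[(E1)] The variance of any map $h:V\to\ell_2$ is at most a constant times the average of $\|h(x)-h(y)\|^2$ over the edges $xy$.
\item[(E2)] If $|A|\ge n/2$ and $r\ge1$, then all but at most $e^{-r}n$ vertices lie within distance $O(r)$ of $A$.
\end{enumerate}

Let $S\subseteq V$ be non-empty and let $f:S\to\ell_2$ be $1$-Lipschitz. Put $\delta(x)=d(x,S)$, and let $\bar f(x)$ be the value of $f$ at a point of $S$ nearest to $x$. Then
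\begin{equation}\label{eq:nearest}
\|\bar f(x)-\bar f(y)\|\le\delta(x)+d(x,y)+\delta(y).
\end{equation}
For an integer $r\ge1$, let $V_r=\{x:\delta(x)\le r\}$.

\begin{lemma}\label{lem:scale}
There is a map $F_r:V_r\to\ell_2$ such that $\|F_r(x)-\bar f(x)\|=O(r)$ for all $x\in V_r$, and $\|F_r(x)-F_r(y)\|=O(1)$ for all adjacent $x,y\in V_r$.
\end{lemma}

\begin{proof}
We first find an absolute constant $C_1$ and a point $y_0\in\ell_2$ such that
$$
Q=\{x\in V_r:\|\bar f(x)-y_0\|>C_1r\}
$$
has at most $e^{-r}n$ elements. Any $y_0$ will do if $|V_r|\le e^{-r}n$, so assume otherwise. By (E2), the median of $\delta$ is $O(r)$. By (E1), its variance is $O(1)$. So the average of $\delta^2$ is $O(r^2)$. By \eqref{eq:nearest} and (E1), the variance of $\bar f$ is $O(r^2)$. Let $y_0$ be the mean of $\bar f$. Then $\|\bar f-y_0\|=O(r)$ on some set $A$ with $|A|\ge n/2$. By \eqref{eq:nearest}, we have $\|\bar f(x)-y_0\|=O(r)$ for every $x\in V_r$ within distance $O(r)$ of $A$. Now (E2) bounds the size of $Q$.

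Next, take $r$ copies of each edge spanned by $Q$ and $r+10$ copies of each vertex of $Q$. Lemma \ref{lem:sparse}, applied to the subsets of $Q$, verifies Hall's condition for matching every edge copy to a copy of one of its endpoints. Such a matching yields a bipartite multigraph between the edges spanned by $Q$ and the vertices of $Q$, with degree $r$ on the edge side and at most $r+10$ on the vertex side. By K\"onig's theorem, it splits into $r+10$ matchings. Choose one of these uniformly at random. If $x\in Q$ is matched to the edge $xy$, put $\phi(x)=y$. For all other $x\in V_r$, put $\phi(x)=x$. For each edge $xy$ spanned by $Q$,
$$
\pr\big(\phi(x)=y\ \text{ or }\ \phi(y)=x\big)\ge\frac{r}{r+10}\ge1-\frac{10}r .
$$

For $x\in V_r$, define
$$
h_\phi(x)=\frac1r\sum_{j=0}^{r-1}\bar f(\phi^j(x)),\qquad h(x)=\E\, h_\phi(x).
$$
Since $\phi$ maps $V_r$ to itself, \eqref{eq:nearest} gives $\|h_\phi(x)-\bar f(x)\|\le3r$. So $\|h_\phi(x)-h_\phi(y)\|\le9r$ for all adjacent $x,y\in V_r$. If $\phi(x)=y$, the difference telescopes:
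$$
\|h_\phi(x)-h_\phi(y)\|=\frac1r\|\bar f(x)-\bar f(\phi^r(x))\|\le3 .
$$
Therefore $\|h(x)-h(y)\|\le93$ for every edge $xy$ spanned by $Q$.

Let $\Pi$ be the nearest-point projection onto the ball of radius $(C_1+6)r$ around $y_0$, and put
$$
F_r(x)=y_0+h(x)-\Pi(h(x)).
$$
Then $\|F_r(x)-\bar f(x)\|\le(C_1+9)r$. Since $\Pi$ is $1$-Lipschitz, $F_r$ changes by $O(1)$ along edges spanned by $Q$. If $x,y\in V_r$ are adjacent and $x\notin Q$, then $h(x)$ and $h(y)$ both lie in the ball, so $F_r(x)=F_r(y)=y_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:expanders}]
We glue the scales in the manner of Whitney. Put $F=f$ on $S$. If $2^k\le\delta(x)\le2^{k+1}$ with $k\ge0$, put
$$
F(x)=(1-\alpha(x))\,F_{2^{k+1}}(x)+\alpha(x)\,F_{2^{k+2}}(x),\qquad \alpha(x)=2^{-k}\delta(x)-1 .
$$
The definitions agree when $\delta(x)$ is a power of 2.

Let $xy$ be an edge. If it meets $S$, then $\|F(x)-F(y)\|=O(1)$ by Lemma \ref{lem:scale} and \eqref{eq:nearest}. Otherwise, the integers $\delta(x)$ and $\delta(y)$ lie in a common interval $[2^k,2^{k+1}]$. Then $|\alpha(x)-\alpha(y)|\le2^{-k}$ and $\|F_{2^{k+1}}(x)-F_{2^{k+2}}(x)\|=O(2^k)$, so again $\|F(x)-F(y)\|=O(1)$. Hence $e(\mathsf G,\ell_2)=O(1)$.

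Now choose such graphs $\mathsf G_1,\mathsf G_2,\ldots$ with strictly increasing diameters. Let $X$ be their disjoint union, where points of $\mathsf G_i$ and $\mathsf G_j$ are at distance $\diam(\mathsf G_j)$ for $i<j$. On an $n$-vertex expander, the lazy random walk moves a distance of order $\log n$ in $O(\log n)$ steps. So $X$ has Markov type $p$ for no $p>1$.

Let $f$ be $1$-Lipschitz on a non-empty set $S\subseteq X$. Choose $s_0\in S\cap\mathsf G_{j_0}$ with $j_0$ minimal. Extend $f$ separately on each graph that meets $S$, and use the constant value $f(s_0)$ on the others. The extension is constant on $\bigcup_{i<j_0}\mathsf G_i$. For $j\ge j_0$, its values on $\bigcup_{i\le j}\mathsf G_i$ are within $O(\diam(\mathsf G_j))$ of $f(s_0)$. It is therefore $O(1)$-Lipschitz.
\end{proof}

\section{An extension form of Kwapie\'n's theorem}
\label{sec:kwapien}

In this section $p=2$. Let $\{\mathfrak g_i\}$ be independent standard Gaussians. The Gaussian type and cotype constants $T(X)$ and $C(X)$ of a Banach space $X$ are the least constants such that, for all $x_1,\ldots,x_m\in X$,
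$$
C(X)^{-2}\sum_i\|x_i\|^2\le\E\Big\|\sum_i\mathfrak g_ix_i\Big\|^2\le T(X)^2\sum_i\|x_i\|^2 .
$$
Kwapie\'n's theorem states that $d_X\le T(X)\,C(X)$; see \cite{Kwapien72} and \cite[Ch.~3]{Pisier86}. That Ball's invariants dominate their linear counterparts is essentially known (cf.\ \cite{Ball92,MN13}). We include a proof because we need constant 1.

\begin{lemma}\label{lem:gauss}
$T(X)\le\cM_2(X)$ and $C(X)\le\cN_2(X)$.
\end{lemma}

\begin{proof}
Fix $x_1,\ldots,x_m\in X$, and put $A=\sum_i\|x_i\|^2$ and $A'=\E\|\sum_i\mathfrak g_ix_i\|^2$. Consider the chain on $\{1,\ldots,l\}^m$ that adds a uniformly random sign to a uniformly random coordinate, and stays put if this would leave the box. Its stationary measure is uniform. Let $f(z)=\sum_iz_ix_i$, so that $D_f(1)\le A/m$.

Let $S_k$ be a sum of $k$ independent vectors, each uniform on $\{\pm x_1,\ldots,\pm x_m\}$ counted with multiplicity. As $l\to\infty$, we have $D_f(k)\to\E\|S_k\|^2$. Since $D_f(k)\le k^2A$, dominated convergence applies to $\E D_f(\tau_t)$. The finite-dimensional central limit theorem, with a fourth moment bound, gives $\E\|S_k\|^2/k\to A'/m$. Therefore
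\begin{equation}\label{eq:clt}
\lim_{t\to\infty}\lim_{l\to\infty}\frac1t\,\E\, D_f(\tau_t)=\frac{A'}m .
\end{equation}
This implies $A'\le\cM_2(X)^2A$.

Now fix $N>\cN_2(X)$ and $t>0$, and choose $h$ with $2\|h-f\|_2^2+tD_h(1)\le N^2\,\E D_f(\tau_t)$. The right side is bounded in $l$. Let $y_i$ be the average increment of $h$ over the edges of the box in direction $i$. By Jensen's inequality,
$$
D_h(1)\ge\frac{1-1/l}{m}\sum_i\|y_i\|^2 .
$$
By telescoping, $(l-1)(y_i-x_i)$ is the difference between the averages of $h-f$ over two opposite faces. Each face has measure $1/l$, so each average has norm at most $\sqrt l\,\|h-f\|_2$. Hence $y_i\to x_i$ as $l\to\infty$. Letting $l\to\infty$ and then $t\to\infty$, and using \eqref{eq:clt}, we get $A\le N^2A'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kwapien}]
By Kwapie\'n's theorem, Lemma \ref{lem:gauss} and Theorem \ref{thm:main},
$$
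d_X\le T(X)\,C(X)\le\cM_2(X)\,\cN_2(X)=\sup_n e_0(X^n,X^n)\le e(\ell_2(X),\ell_2(X)).
$$
For the upper bound, note that $\ell_2(X)$ is within distance $d_X$ of a Hilbert space. Kirszbraun's theorem then gives an extension, with a loss of $d_X$ in the source and $d_X$ in the target.
\end{proof}

\end{document}
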